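\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\tor}{{\mathbb T}}
\newcommand{\Erw}{{\mathbb E}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\les}{\lesssim}
\newcommand{\gtr}{\gtrsim}
\newcommand{\what}{\widehat}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{On the exact exponent in the Hardy-Littlewood\\ majorant problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{The majorant constant: Old and new bounds}

The subject of this paper is the exact rate at which the majorant inequality of Hardy and Littlewood fails. For a finite nonempty set $A\subset\Z$ write $D_A(\theta)=\sum_{n\in A}e(n\theta)$, where $e(\theta)=e^{2\pi i\theta}$. Given $p\ge2$, let $B_p(A)$ be the least constant such that
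\begin{equation}
\label{eq:def}
\sup_{|a_n|\le1}\Big\|\sum_{n\in A}a_n e(n\cdot)\Big\|_p\le B_p(A)\,\|D_A\|_p,
\end{equation}
the norms being taken on $\tor=\R/\Z$. For integers $1\le M\le N$ put
\[
B_p(N,M)=\max\{B_p(A)\:|\:A\subset[1,N],\ |A|=M\},\qquad B_p(N)=\max_{M}B_p(N,M).
\]
The problem is to find the smallest $\gamma$ with $B_p(N)\les N^\gamma$, and more generally the order of $B_p(N,M)$. It was raised by Mockenhaupt~\cite{M} in connection with the restriction conjecture, and it is the starting point of the paper of Mockenhaupt and Schlag~\cite{MS}. Here and below, the constants in $\les$, $\gtr$ and $\asymp$ depend only on~$p$.

Hardy and Littlewood~\cite{HL} noted that $B_p(A)=1$ when $p$ is an even integer, and that this is false for $p=3$. For every other $p>2$, Boas~\cite{Bo} showed that $B_p(N)>1$ for large $N$, and Bachelis~\cite{Ba} that $B_p(N)$ is unbounded. Power growth was established by Green and Ruzsa~\cite{GR} for $p=3$ and, independently, in the published version of~\cite{MS} for all non-even $p>2$. These constructions take products of a fixed small counterexample, and the powers they yield are very small. Many particular sets behave much better. Random sets satisfy $B_p(A)\le N^{o(1)}$ by~\cite{MS}, and $B_p(A)$ is bounded for the primes~\cite{G} and for the sparse sets of~\cite{KMT}. For the related question of when the constant is exactly one, see~\cite{GGPRY} and~\cite{P+}.

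The known upper bounds come from interpolation, and it is useful to arrange the argument as follows. Let $A\subset[1,N]$ and $|A|=M$. Since $\|D_A\|_2^2=M$, and $|D_A(\theta)|\ge M/2$ for $|\theta|\le 1/(6N)$, one has
\begin{equation}
\label{eq:trivial}
\|D_A\|_p^p\gtr \max\big(M^{\frac p2},\,M^pN^{-1}\big).
\end{equation}
Suppose that $r\ge p>2$, and that every $f=\sum_{n\in A}a_ne(n\cdot)$ with $|a_n|\le1$ satisfies
\begin{equation}
\label{eq:star}
\|f\|_r^r\le M^{r-p}\,\|D_A\|_p^p.
\end{equation}
Set $\kappa=\frac{r-p}{r-2}$, so that $p=2\kappa+r(1-\kappa)$ and $(r-p)(1-\kappa)=(p-2)\kappa$. By H\"older's inequality,
\[
\|f\|_p^p\le\|f\|_2^{2\kappa}\,\|f\|_r^{r(1-\kappa)}\le M^{(p-1)\kappa}\,\|D_A\|_p^{p(1-\kappa)}.
\]
Together with~\eqref{eq:trivial} this gives
\begin{equation}
\label{eq:interp}
B_p(A)^p\les\Delta^{\kappa},\qquad\text{where}\quad
\Delta=\Delta_p(N,M):=\min\big(M^{\frac p2-1},\,N/M\big)\le N^{1-\frac2p}.
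\end{equation}
For $2<p\le4$, condition~\eqref{eq:star} holds with $r=4$, because $\|f\|_4\le\|D_A\|_4$ and $\|D_A\|_\infty=M$. The outcome is
\begin{equation}
\label{eq:GR}
B_p(N)\les N^{\frac{(p-2)(4-p)}{2p^2}}\qquad(2<p\le4).
\end{equation}
This bound is due to Green and Ruzsa~\cite{GR}, who adapted an argument from~\cite{M}. As far as we know it has not been improved, and no published lower bound comes close to it.

We solve the problem for every real $p$ in the interval $[\frac83,4]$. The answer is
\begin{equation}
\label{eq:answer}
B_p(N)\asymp N^{\gamma(p)},\qquad
\gamma(p)=\begin{cases}
\dfrac{p-2}{2p^2}&\text{if }\frac83\le p\le3,\\[2.5ex]
\dfrac{(p-2)(4-p)}{2p^2}&\text{if }3\le p\le4.
\end{cases}
\end{equation}
In fact, Theorem~\ref{thm:main} gives the order of $B_p(N,M)$ for all $M$ and $N$. Thus the interpolation bound~\eqref{eq:GR} is sharp on all of $[3,4]$. On the other hand, it misses the truth by a power of $N$ at every point of $(2,3)$, see also Corollary~\ref{cor:small_p}.

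The upper bound for $p<3$ rests on a new inequality of majorant type. If $\frac83\le p\le3$ and $|\hat f(n)|\le\hat g(n)$ for all $n$, then
\begin{equation}
\label{eq:new}
\int_\tor|f|^{2p-2}\le g(0)^{p-2}\int_\tor|g|^p.
\end{equation}
In other words, \eqref{eq:star} holds with $r=2p-2$, and no smaller $r$ will do. Notice that the restriction exponent $p=\frac{2d}{d-1}$ corresponds to the Tomas-Stein exponent $2p-2=\frac{2(d+1)}{d-1}$. The proof of~\eqref{eq:new} begins with the $TT^*$ argument of Tomas~\cite{T}. In place of pointwise decay of $g$, which is not available, it uses that $|g|^2$ majorizes $|f|^2$. Restriction estimates for square integrable densities under averaged decay hypotheses can be found in~\cite{CFO} and~\cite{FR}.

For the lower bounds we use stacks of parabolas $\{(j,v,v^2/j)\}$ over a prime field. Summing over the $j^{\rm th}$ parabola produces a Gauss sum, whose sign is the Legendre symbol $\chi(j)$. This reverses the usual roles of the coefficients: constant coefficients lead to a flat polynomial in $j$, whereas the coefficients $\chi(j)$ lead to a Dirichlet kernel. The full stack is the cone in $\F_q^3$, and the underlying phenomenon is due to Mockenhaupt and Tao~\cite{MT}. They used the quadratic residues to show that this cone has no extension estimates below~$L^4$. To reach a continuum of exponents we shorten the stack when $p>3$, and we wrap it around a short cycle when $p<3$. The two branches of~\eqref{eq:answer} come from these two operations.

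The last section treats all $p>2$. With $\sigma=\dist(p,2\Z)$, we show in Theorem~\ref{thm:all_p} that the exponent lies between $\sigma/(2p^2)$ and $(2-\sigma)\sigma/(2p^2)$. It is therefore always determined up to a factor less than two. We do not find its exact value for $2<p<\frac83$, nor for general $p>4$.

\section{The majorant exponent has a corner at $p=3$}
\label{sec:main}

\begin{theorem}
\label{thm:main}
Let $\frac83\le p\le4$ and $\kappa(p)=\frac12\min(1,4-p)$. Then for all integers $1\le M\le N$,
\begin{equation}
\label{eq:main}
B_p(N,M)\asymp\min\big(M^{\frac p2-1},\,N/M\big)^{\kappa(p)/p}.
\end{equation}
In particular, $B_p(N)\asymp N^{\kappa(p)(p-2)/p^2}$, which is~\eqref{eq:answer}. The lower bounds in both statements hold for all $2<p\le4$.
\end{theorem}

\noindent
The second statement follows from the first by taking $M=\lceil N^{2/p}\rceil$. This is the size at which the two terms in~\eqref{eq:trivial} agree. For larger sets, \eqref{eq:main} should be compared with the bound $(N/M)^{1/p}$ that is obtained in~\cite{MS} from the Hausdorff-Young inequality.

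We write $\Z_m=\Z/m\Z$, and $\Erw_{x\in X}$ denotes the average over a finite set~$X$.

\subsection{A majorant inequality from $L^p$ to $L^{2p-2}$}

\begin{prop}
\label{prop:ineq}
Let $\frac83\le p\le3$, and let $f,g$ be trigonometric polynomials with $|\hat f(n)|\le\hat g(n)$ for all $n\in\Z$. Then
\[
\|f\|_{2p-2}^{2p-2}\le g(0)^{p-2}\,\|g\|_p^p.
\]
\end{prop}
\begin{proof}
Put $s=2p-4$, so that $\frac43\le s\le2$, and let $I=\int|f|^{s+2}$ and $h=f|f|^s$. We may assume that $I>0$. By Parseval's identity and Cauchy-Schwarz,
\[
I=\sum_n\hat f(n)\overline{\hat h(n)}\le\sum_n\hat g(n)|\hat h(n)|
\le g(0)^{\frac12}\Big(\sum_n\hat g(n)|\hat h(n)|^2\Big)^{\frac12}.
\]
The last sum equals $\iint g(x-y)\overline{h(x)}h(y)\,dx\,dy$. Hence
\begin{equation}
\label{eq:TT}
I^2\le g(0)\iint|g(x-y)|\,|f(x)f(y)|^{s+1}\,dx\,dy.
\end{equation}
Since $\frac2s+(s+2)(1-\frac1s)=s+1$, the integrand in~\eqref{eq:TT} is
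\[
\Big(|g(x-y)|^s\,|f(x)f(y)|^2\Big)^{\frac1s}\Big(|f(x)f(y)|^{s+2}\Big)^{1-\frac1s}.
\]
H\"older's inequality therefore yields $I^2\le g(0)\,T^{\frac1s}I^{2-\frac2s}$, that is,
\begin{equation}
\label{eq:IT}
I^2\le g(0)^s\,T,\qquad T:=\iint|g(x-y)|^s\,|f(x)|^2\,|f(y)|^2\,dx\,dy.
\end{equation}
The gain is that $f$ now appears only through $|f|^2$, and
\[
\big|\what{|f|^2}(n)\big|=\Big|\sum_m\hat f(m+n)\overline{\hat f(m)}\Big|
\le\sum_m\hat g(m+n)\hat g(m)=\what{|g|^2}(n).
\]
Let $t=p/s$. Our assumption on $p$ means that $\frac32\le t\le2$, and the exponent conjugate to $2t=\frac p{p-2}$ is $\frac p2\le2$. By H\"older's inequality and two applications of Hausdorff-Young,
\begin{align}
T=\sum_n\what{|g|^s}(n)\,\big|\what{|f|^2}(n)\big|^2
&\le\big\|\what{|g|^s}\big\|_{\ell^{t'}}\,\big\|\what{|g|^2}\big\|_{\ell^{2t}}^2 \notag\\
&\le\big\||g|^s\big\|_t\,\big\||g|^2\big\|_{p/2}^2=\|g\|_p^{s+4}=\|g\|_p^{2p}. \label{eq:HY}
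\end{align}
The proposition follows from~\eqref{eq:IT} and~\eqref{eq:HY}.
\end{proof}

\subsection{Sampling and digit expansions}

Our examples are built in products of cyclic groups. To move them to the circle we rely on the sampling theorem of Marcinkiewicz and Zygmund, see~\cite{Z}, Chapter~X, \S7; it is used for a similar purpose in~\cite{MT}. It states that if $1<p<\infty$ and $P$ is a trigonometric polynomial whose frequencies lie among $m$ consecutive integers, then
\begin{equation}
\label{eq:MZ}
\Erw_{y\in\Z_m}\big|P(\alpha+y/m)\big|^p\asymp\|P\|_p^p\qquad\text{for every }\alpha\in\tor.
\end{equation}
The constants are independent of $m$, $\alpha$ and~$P$.

\begin{lemma}
\label{lem:digits}
Let $G=\Z_{m_0}\times\dots\times\Z_{m_d}$. Represent $n\in G$ by integers $0\le n_i<m_i$, and define a bijection $\iota:G\to[1,|G|]$ by
\[
\iota(n)=1+n_0+m_0n_1+\dots+m_0\cdots m_{d-1}n_d.
\]
Then for $1<p<\infty$ and all complex numbers $c_n$,
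\[
\Big\|\sum_{n\in G}c_n\,e(\iota(n)\cdot)\Big\|_p^p\asymp
\Erw_{x\in G}\Big|\sum_{n\in G}c_n\,e\Big(\frac{n_0x_0}{m_0}+\dots+\frac{n_dx_d}{m_d}\Big)\Big|^p,
\]
with constants that depend only on $p$ and~$d$.
\end{lemma}
\begin{proof}
The case $d=0$ is~\eqref{eq:MZ}. For $d\ge1$ write $\iota(n)=1+n_0+m_0n'$ and $P(\alpha,\beta)=\sum_nc_ne(n_0\alpha+n'\beta)$. Substituting $\theta=(\beta+y)/m_0$, the left-hand side becomes
\[
\int_0^1|P(\theta,m_0\theta)|^p\,d\theta
=\int_0^1\Erw_{y\in\Z_{m_0}}\Big|P\Big(\frac{\beta+y}{m_0},\beta\Big)\Big|^p\,d\beta
\asymp\Erw_{x_0\in\Z_{m_0}}\int_0^1\Big|P\Big(\frac{x_0}{m_0},\beta\Big)\Big|^p\,d\beta.
\]
In the last step~\eqref{eq:MZ} was applied in the first variable, once with $\alpha=\beta/m_0$ and once with $\alpha=0$. Now use induction on $d$ for each fixed~$x_0$.
\end{proof}

We shall also need an elementary bound. If $J$ is an interval of at most $K$ integers, $1\le L\le K$ and $p>1$, then
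\begin{equation}
\label{eq:dirichlet}
\Erw_{x\in\Z_L}\Big|\sum_{j\in J}e(jx/L)\Big|^p\les\frac{K^p}{L}.
\end{equation}
Indeed, the modulus of the sum is at most $K$ for $x=0$, and at most $L/(2|x|)\le K/(2|x|)$ for $0<|x|\le L/2$.

\subsection{Character sums}

Let $q$ be an odd prime, and let $\chi$ be the Legendre symbol modulo~$q$, with $\chi(0)=0$. We write $e_q(z)=e(z/q)$ for $z\in\F_q$. The Gauss sum $\tau=\sum_te_q(t^2)$ has modulus $\sqrt q$, and for $z,c\in\F_q$ with $c\ne0$,
\begin{equation}
\label{eq:gauss}
\sum_{t\in\F_q}\chi(t)e_q(tz)=\tau\chi(z),\qquad
\sum_{v\in\F_q}e_q(zv+cv^2)=\tau\chi(c)\,e_q\Big(-\frac{z^2}{4c}\Big).
\end{equation}
We use Weil's theorem in the following form, see~\cite{W} or~\cite{S}, Chapter~II. If $P\in\F_q[u]$ has degree $d\ge1$ and is not a constant multiple of a square, then
\begin{equation}
\label{eq:weil}
\Big|\sum_{u\in\F_q}\chi(P(u))\,e_q(\xi u)\Big|\le d\sqrt q\qquad\text{for all }\xi\in\F_q.
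\end{equation}
The next lemma is a standard type of consequence of~\eqref{eq:weil}. It provides flat character polynomials of every length up to~$q/2$.

\begin{lemma}
\label{lem:flat}
For every integer $1\le K\le q/2$ there is an interval $J\subset[1,q-1]$ of $K$ integers such that
\[
\Big\|\sum_{j\in J}\chi(j)e(j\cdot)\Big\|_4^4\le18K^2.
\]
\end{lemma}
\begin{proof}
For $h\in\Z_q$ let $F_h(\theta)=\sum_{j=1}^K\chi(h+j)e(j\theta)$. Then
\[
\|F_h\|_4^4=\sum_{|a|<K}|C_a(h)|^2,\qquad C_a(h)=\sum_{j\in I_a}\psi_a(h+j),
\]
where $\psi_a(u)=\chi(u(u+a))$ and $I_a=[1,K]\cap[1-a,K-a]$. For $0<|a|<K$, the function $C_a$ is the convolution on $\Z_q$ of $\psi_a$ with the indicator of~$-I_a$. By~\eqref{eq:weil}, convolution with $\psi_a$ has norm at most $2\sqrt q$ on $\ell^2(\Z_q)$. Thus $\sum_h|C_a(h)|^2\le4qK$. Since $|C_0(h)|\le K$, it follows that
\[
\sum_{h\in\Z_q}\|F_h\|_4^4\le qK^2+2K\cdot4qK=9qK^2.
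\]
There are $q-K\ge q/2$ integers $h$ with $0\le h\le q-1-K$. One of them satisfies $\|F_h\|_4^4\le18K^2$, and we take $J=[h+1,h+K]$.
\end{proof}

\subsection{Stacks of parabolas}

In the following proposition $K$ is the height of the stack, and $L$ is the length of the cycle around which it is wrapped.

\begin{prop}
\label{prop:stack}
Let $2<p\le4$, let $q\ge7$ be prime, and let $1\le L\le K\le q/2$ be integers. There are a set $A\subset[1,Lq^2]$ with $|A|=(q-1)K$ and signs $a_n=\pm1$ such that
\begin{align}
\|D_A\|_p^p&\les(qK)^{\frac p2}+\frac{(qK)^p}{Lq^2}, \label{eq:stack_upper}\\
\Big\|\sum_{n\in A}a_ne(n\cdot)\Big\|_p^p&\gtr(qK)^{\frac p2}\,K^{\frac p2-1}. \label{eq:stack_lower}
\end{align}
\end{prop}
\begin{proof}
Let $J$ be the interval from Lemma~\ref{lem:flat}. In the group $G=\Z_L\times\Z_q\times\Z_q$ consider
\[
\Gamma=\big\{(j\bmod L,\ v,\ v^2/j)\:\big|\:j\in J,\ v\in\F_q\setminus\{0\}\big\},
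\]
the division being performed in~$\F_q$. The last two coordinates determine $v$ and $j$, so $|\Gamma|=(q-1)K$. We take $A=\iota(\Gamma)$, and we give the sign $\chi(j)$ to the point with parameters $(j,v)$. For a function $b:J\to\{\pm1\}$ put
\[
S_b(x)=\sum_{j\in J}\sum_{v\ne0}b(j)\,e\Big(\frac{jx_0}L\Big)\,e_q\Big(x_1v+x_2\frac{v^2}j\Big),
\qquad W_b(\theta)=\sum_{j\in J}b(j)e(j\theta).
\]
By Lemma~\ref{lem:digits}, the left-hand sides of~\eqref{eq:stack_upper} and~\eqref{eq:stack_lower} are comparable to $\Erw_{x\in G}|S_1(x)|^p$ and $\Erw_{x\in G}|S_\chi(x)|^p$, respectively.

Suppose that $x_2\ne0$ and set $y=-x_1^2/(4x_2)\in\F_q$. We add and subtract the terms with $v=0$, and apply~\eqref{eq:gauss} with $c=x_2/j$. This gives
\begin{equation}
\label{eq:key}
S_b(x)=\tau\chi(x_2)\,W_{b\chi}\Big(\frac{x_0}L+\frac yq\Big)-W_b\Big(\frac{x_0}L\Big).
\end{equation}
Every $y\in\F_q$ arises from exactly $q-1$ pairs $(x_1,x_2)$ with $x_2\ne0$. If $x_2=0$, then $S_b(x)$ equals $-W_b(x_0/L)$ for $x_1\ne0$, and $(q-1)W_b(x_0/L)$ for $x_1=0$.

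Taking $b=1$, we obtain
\[
\Erw_{x\in G}|S_1(x)|^p\les q^{\frac p2}\,\Erw_{x_0\in\Z_L}\Erw_{y\in\Z_q}\Big|W_\chi\Big(\frac{x_0}L+\frac yq\Big)\Big|^p
+q^{p-2}\,\Erw_{x_0\in\Z_L}\Big|W_1\Big(\frac{x_0}L\Big)\Big|^p.
\]
For each $x_0$ the average over $y$ is $\les\|W_\chi\|_p^p\le\|W_\chi\|_4^p\les K^{p/2}$, by~\eqref{eq:MZ} and Lemma~\ref{lem:flat}. The second term is $\les q^{p-2}K^p/L$ by~\eqref{eq:dirichlet}. This proves~\eqref{eq:stack_upper}.

Now take $b=\chi$, so that $W_{b\chi}=W_1$. If $\dist(\theta,\Z)\le1/(2K)$, then $|W_1(\theta)|\ge2K/\pi$. For each $x_0$, at least $\lfloor q/K\rfloor\ge q/(2K)$ values of $y$ place $\theta=x_0/L+y/q$ in this arc. At the corresponding points $x$, \eqref{eq:key} and $q\ge7$ imply
\[
|S_\chi(x)|\ge\frac2\pi\sqrt q\,K-K\ge\frac14\sqrt q\,K.
\]
These points make up a proportion at least $\frac{q-1}{2qK}$ of~$G$. Hence $\Erw_{x\in G}|S_\chi(x)|^p\gtr q^{p/2}K^{p-1}$, which is~\eqref{eq:stack_lower}.
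\end{proof}

We now choose the parameters so that the two terms in~\eqref{eq:stack_upper} are comparable. For $p\le3$ the stack has essentially full height, $K\asymp q$. For $p\ge3$ it is not wrapped, $L=K$.

\begin{cor}
\label{cor:block}
Let $2<p\le4$ and $\kappa=\kappa(p)$. For every real $m\ge1$ there are a set $A_0\subset[1,m^{p/2}]$ with $|A_0|\le m$ and signs $a_n=\pm1$ such that
\[
\|D_{A_0}\|_p^p\les m^{\frac p2},\qquad
\Big\|\sum_{n\in A_0}a_ne(n\cdot)\Big\|_p^p\gtr m^{\frac p2}\,m^{\kappa(\frac p2-1)}.
\]
\end{cor}
\begin{proof}
If $m<196$, take $A_0=\{1\}$. Otherwise let $\lambda=\frac p2-2+2\kappa$. Then $\lambda=\frac p2-1$ for $p\le3$ and $\lambda=\kappa$ for $p\ge3$, so that $0\le\lambda\le\kappa\le\frac12$ in both cases. By Bertrand's postulate we can choose a prime $q$, and integers $K$ and $L$, with
\[
\tfrac12m^{1-\kappa}\le q\le m^{1-\kappa},\qquad K=\lceil m^\kappa/8\rceil,\qquad L=\lceil m^\lambda/8\rceil.
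\]
Then $q\ge\frac12\sqrt m\ge7$ and $L\le K\le\frac14\sqrt m\le q/2$. Moreover, $K\le m^\kappa$ and $L\le m^\lambda$. Consequently $qK\le m$ and $Lq^2\le m^{p/2}$, and both inequalities are equalities up to constants. Proposition~\ref{prop:stack} gives the required set.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}

Write $\kappa=\kappa(p)$. We begin with the upper bound. If $3\le p\le4$, then~\eqref{eq:star} holds with $r=4$, and $\frac{r-p}{r-2}=\frac{4-p}2=\kappa$. If $\frac83\le p\le3$, then Proposition~\ref{prop:ineq} with $g=D_A$ shows that~\eqref{eq:star} holds with $r=2p-2$, and $\frac{r-p}{r-2}=\frac12=\kappa$. In both cases~\eqref{eq:interp} is the desired estimate.

For the lower bound let $2<p\le4$ and $N'=\lfloor N/2\rfloor$. If $M>N'$, then $\Delta_p(N,M)<2$, and it suffices to note that $B_p(A)\ge1$ for every~$A$. So assume that $M\le N'$. Define $m\in[1,M]$ and $H$ by
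\[
m^{\frac p2-1}=\min\big(M^{\frac p2-1},\,N'/M\big),\qquad
H=M^{p-1}m^{1-\frac p2}=\max\big(M^{\frac p2},\,M^p/N'\big).
\]
We shall thicken the set from Corollary~\ref{cor:block}, and then add points until its size is exactly~$M$.

Let $A_0$ and $a_n$ be as in that corollary, and put $\ell=\lfloor M/m\rfloor\asymp M/m$ and
\[
A_1=\{\ell(n-1)+i\:|\:n\in A_0,\ 1\le i\le\ell\}.
\]
Then $|A_1|\le M$, and $A_1\subset[1,N']$ because $\ell m^{p/2}\le Mm^{p/2-1}\le N'$. Let $f$ be the polynomial with spectrum $A_1$ whose coefficient at $\ell(n-1)+i$ is~$a_n$. Apply Lemma~\ref{lem:digits} with $G=\Z_\ell\times\Z_{\lfloor m^{p/2}\rfloor}$. For both $D_{A_1}$ and $f$, the average over $G$ splits into a product. The first factor equals $\ell^{p-1}$, and by~\eqref{eq:MZ} the second is comparable to the corresponding quantity in Corollary~\ref{cor:block}. Since $\ell^{p-1}m^{p/2}\asymp H$, we obtain
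\begin{equation}
\label{eq:thick}
\|D_{A_1}\|_p^p\les H,\qquad\|f\|_p^p\gtr H\,m^{\kappa(\frac p2-1)}.
\end{equation}

The missing $M_2=M-|A_1|$ points are taken from a randomly perturbed arithmetic progression, as in~\cite{MS}. Let $w=\lfloor N'/M\rfloor\asymp N'/M$. For $1\le i\le M_2$ choose $\xi_i$ independently and uniformly from the $w$ integers in $(N'+(i-1)w,\,N'+iw]$. The set $A_2=\{\xi_1,\dots,\xi_{M_2}\}$ lies in $(N',N]$, and
\[
D_{A_2}(\theta)=\frac1w\sum_{n=N'+1}^{N'+M_2w}e(n\theta)+\sum_{i=1}^{M_2}Z_i(\theta),
\qquad Z_i(\theta)=e(\xi_i\theta)-\Erw\,e(\xi_i\theta).
\]
The $p^{\rm th}$ power of the $L^p$ norm of the first term is $\les w^{-p}(M_2w)^{p-1}\les M^p/N'$. For fixed $\theta$ the variables $Z_i(\theta)$ are independent, have mean zero, and are bounded by~$2$. Expanding the fourth power gives $\Erw\,\|\sum_iZ_i\|_4^4\les M^2$. As $p\le4$, some choice of the $\xi_i$ therefore satisfies $\|D_{A_2}\|_p^p\les H$.

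The set $A=A_1\cup A_2\subset[1,N]$ has exactly $M$ elements, and $\|D_A\|_p^p\les H$. The polynomial $f$ is admissible in~\eqref{eq:def}, with coefficients zero on~$A_2$. By~\eqref{eq:thick},
\[
B_p(A)^p\gtr m^{\kappa(\frac p2-1)}\asymp\Delta_p(N,M)^\kappa,
\]
and the theorem is proved. \qed

\begin{remark}
\label{rem:sharp}
The exponent $2p-2$ in Proposition~\ref{prop:ineq} cannot be lowered. Indeed, suppose that $2<p\le4$, $r\ge p$, and that~\eqref{eq:star} holds up to a constant factor for all sets~$A$. Comparing~\eqref{eq:interp} with the lower bound just proved gives $\frac{r-p}{r-2}\ge\kappa(p)$, which means that $r\ge\min(2p-2,4)$.
\end{remark}

\subsection{Exponents below $\frac83$}

The assumption $p\ge\frac83$ was needed only in~\eqref{eq:HY}, where the Hausdorff-Young inequality requires $t\le2$. For smaller $p$ one can still use the endpoint case of Proposition~\ref{prop:ineq}.

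\begin{cor}
\label{cor:small_p}
If $2<p<\frac83$, then $\Delta^{\frac12}\les B_p(N,M)^p\les\Delta^{\frac{10-3p}4}$, where $\Delta=\Delta_p(N,M)$. In particular,
\[
N^{\frac{p-2}{2p^2}}\les B_p(N)\les N^{\frac{(p-2)(10-3p)}{4p^2}}.
\]
\end{cor}
\begin{proof}
The lower bound is contained in Theorem~\ref{thm:main}. For $f$ as in~\eqref{eq:star}, Proposition~\ref{prop:ineq} at the exponent $\frac83$ gives
\[
\|f\|_{10/3}^{10/3}\le M^{\frac23}\,\|D_A\|_{8/3}^{8/3}\le M^{\frac{10}3-p}\,\|D_A\|_p^p.
\]
So~\eqref{eq:star} holds with $r=\frac{10}3$, and the upper bound follows from~\eqref{eq:interp}.
\end{proof}

\noindent
Since $\frac{10-3p}4<\frac{4-p}2$ for $p>2$, this improves on~\eqref{eq:GR} throughout the remaining range. We do not know whether the lower bound in Corollary~\ref{cor:small_p} is sharp.

\section{Passing to the moment curve}
\label{sec:moment}

Let $p=2k+2\vartheta$, where $k\ge1$ is an integer and $0<\vartheta<1$. Fix a prime $q>2k$ and an integer $1\le L\le q$. In $G=\Z_L\times\Z_q^{2k}$ we consider the wrapped cone
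\begin{equation}
\label{eq:cone}
\Gamma=\big\{(t\bmod L,\ tu,\ tu^2,\ \dots,\ tu^{2k})\:\big|\:1\le t\le q-1,\ u\in\F_q\setminus\{0\}\big\}.
\end{equation}
The coordinates $tu$ and $tu^2$ determine $t$ and~$u$. It is convenient to write points of $G$ as pairs $(x_0,P)$, where $P(u)=x_1u+\dots+x_{2k}u^{2k}$ ranges over the space $\calP$ of polynomials over $\F_q$ with degree at most $2k$ and $P(0)=0$. For $b=1$ or $b=\chi$ define
\[
W_b(\theta)=\sum_{t=1}^{q-1}b(t)e(t\theta),\qquad
Q_{b,P}(\theta)=\sum_{u\in\F_q}W_b\Big(\theta+\frac{P(u)}q\Big).
\]
Then $|W_b|\le q$, and the frequencies of $Q_{b,P}$ lie in $[1,q-1]$. The exponential sum over $\Gamma$ with coefficients $b(t)$ is
\begin{equation}
\label{eq:SQ}
S_b(x_0,P)=Q_{b,P}(x_0/L)-W_b(x_0/L).
\end{equation}

\subsection{The sum with constant coefficients}

\begin{lemma}
\label{lem:cone_upper}
One has $\Erw_{G}|S_1|^p\les q^p+q^{2p-2k}/L$.
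\end{lemma}
\begin{proof}
We have $S_1(x_0,0)=(q-1)W_1(x_0/L)$. By~\eqref{eq:dirichlet}, the points with $P=0$ thus contribute $\les q^{2p-2k}/L$. In view of~\eqref{eq:SQ}, it remains to show that
\begin{equation}
\label{eq:goal}
\sum_{P\ne0}|Q_{1,P}(\theta)|^p\les q^{2k+p}\qquad\text{for every }\theta\in\tor.
\end{equation}
A nonzero $P\in\calP$ takes each value at most $2k$ times. Hence, for $y\in\Z_q$,
\begin{equation}
\label{eq:roots}
|Q_{1,P}(y/q)|=\big|\,q\cdot\#\{u\:|\:P(u)=-y\}-q\,\big|\le2kq.
\end{equation}
To pass from these points to a general $\theta$ we average over translations. For $c\in\F_q$ let $P_c(u)=P(u+c)-P(c)$. The map $P\mapsto P_c$ permutes $\calP\setminus\{0\}$, and $Q_{1,P_c}(\theta)=Q_{1,P}(\theta-P(c)/q)$. Therefore
\[
\sum_{P\ne0}|Q_{1,P}(\theta)|^p=\sum_{P\ne0}\Erw_{c\in\F_q}\Big|Q_{1,P}\Big(\theta-\frac{P(c)}q\Big)\Big|^p
\le2k\sum_{P\ne0}\Erw_{y\in\Z_q}\Big|Q_{1,P}\Big(\theta+\frac yq\Big)\Big|^p.
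\]
By~\eqref{eq:MZ} we may replace $\theta$ by $0$ on the right-hand side, at the cost of a constant. Now~\eqref{eq:goal} follows from~\eqref{eq:roots}.
\end{proof}

\subsection{The sum with the quadratic character}

\begin{lemma}
\label{lem:cone_lower}
If $q$ is large in terms of $k$, then $\Erw_{G}|S_\chi|^p\gtr q^{\frac{3p}2-k}$.
\end{lemma}
\begin{proof}
Fix $x_0$, put $\alpha=x_0/L$, and choose $y_0\in\Z_q$ with $\dist(\alpha-y_0/q,\Z)\le1/(2q)$. Consider the polynomials
\[
P=cR^2-y_0,\qquad c\in\F_q\setminus\{0\},\quad R\text{ monic of degree }k,\quad cR(0)^2=y_0.
\]
They belong to $\calP$, and there are exactly $(q-1)q^{k-1}$ of them, whether or not $y_0=0$. As $|\calP|=q^{2k}$, it suffices to prove that $|S_\chi(x_0,P)|\ge\frac12q^{3/2}$ for each such~$P$.

By~\eqref{eq:gauss}, $Q_{\chi,P}(y/q)=\tau\sum_u\chi(P(u)+y)$ for $y\in\Z_q$. In particular,
\[
|Q_{\chi,P}(y_0/q)|\ge\sqrt q\,(q-k).
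\]
If $y\ne y_0$, then $P+y$ is not a constant multiple of a square. For otherwise $P+y=cR_1^2$ with $R_1$ monic of degree $k$, and $c(R_1-R)(R_1+R)=y-y_0$ would be a nonzero constant although $R_1+R$ has degree~$k$. So~\eqref{eq:weil} gives $|Q_{\chi,P}(y/q)|\le2kq$ for $y\ne y_0$. Finally, we use the interpolation formula
\[
Q_{\chi,P}(\alpha)=\sum_{y\in\Z_q}Q_{\chi,P}(y/q)\,\Lambda(\alpha-y/q),\qquad
\Lambda(\theta)=\frac1q\sum_{t=0}^{q-1}e(t\theta).
\]
Here $|\Lambda(\alpha-y_0/q)|\ge2/\pi$ and $\sum_y|\Lambda(\alpha-y/q)|\les\log q$. Together with~\eqref{eq:SQ} this yields
\[
|S_\chi(x_0,P)|\ge\frac2\pi\sqrt q\,(q-k)-O(kq\log q)\ge\frac12q^{\frac32}
\]
for large~$q$.
\end{proof}

\subsection{The majorant exponent for arbitrary $p$}

\begin{theorem}
\label{thm:all_p}
Let $p>2$ and $\sigma=\dist(p,2\Z)$. Then for all $N\ge1$,
\[
N^{\frac{\sigma}{2p^2}}\les B_p(N)\les N^{\frac{\sigma(2-\sigma)}{2p^2}}.
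\]
\end{theorem}
\begin{proof}
If $\sigma=0$, then $B_p(N)=1$. Otherwise write $p=2k+2\vartheta$ as above, so that $\sigma=2\min(\vartheta,1-\vartheta)$.

For the lower bound we may assume that $N$ is large. Choose a prime $q$ with $\frac12N^{1/p}\le q\le N^{1/p}$, and let $L=\lfloor q^{\min(2\vartheta,1)}\rfloor$. Then $|G|=Lq^{2k}\le q^p\le N$, so the image $A=\iota(\Gamma)$ of the cone~\eqref{eq:cone} lies in $[1,N]$. By Lemmas~\ref{lem:digits}, \ref{lem:cone_upper} and~\ref{lem:cone_lower},
\[
B_p(A)^p\gtr\frac{q^{\frac{3p}2-k}}{q^p+q^{2p-2k}/L}\asymp\min\big(q^\vartheta,\,Lq^{-\vartheta}\big)\asymp q^{\frac\sigma2}\asymp N^{\frac\sigma{2p}}.
\]

The upper bound is the argument of~\cite{GR}, applied between $2k$ and $2k+2$. Let $A\subset[1,N]$, $|A|=M$, and $f=\sum_{n\in A}a_ne(n\cdot)$ with $|a_n|\le1$. By H\"older's inequality and the majorant property for even exponents,
\begin{align*}
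\|f\|_p^p&\le\|D_A\|_{2k}^{2k(1-\vartheta)}\,\|D_A\|_{2k+2}^{(2k+2)\vartheta}
\le\|D_A\|_p^{2k(1-\vartheta)}\big(M^{2-2\vartheta}\|D_A\|_p^p\big)^{\vartheta}\\
&=\big(M/\|D_A\|_p\big)^{2\vartheta(1-\vartheta)}\,\|D_A\|_p^p.
\end{align*}
Since $M/\|D_A\|_p\les N^{1/p}$ by~\eqref{eq:trivial}, and $2\vartheta(1-\vartheta)=\frac12\sigma(2-\sigma)$, the theorem follows.
\end{proof}

\begin{remark}
Neither side of Theorem~\ref{thm:all_p} gives the correct exponent for all~$p$. By Theorem~\ref{thm:main}, the lower bound is the sharp one on $[\frac83,3]$, and the upper bound is the sharp one on $[3,4]$. It is natural to ask whether the same pattern occurs on $[2k,2k+1]$ and $[2k+1,2k+2]$ for every $k\ge1$. The methods of this paper do not decide this.
\end{remark}

\end{document}
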